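# Beating Factor Two on Unrelated Machines without Medium Jobs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider makespan minimization on unrelated machines, the min-max counterpart of the Santa Claus problem. Call a machine *separated* if none of its processing times lies in $(\varepsilon\,\mathrm{OPT},\mathrm{OPT}/2]$, where $\varepsilon>0$ is a suitable constant. We give a randomized quasi-polynomial-time algorithm that, on any instance, loads every separated machine by at most $(2-\varepsilon)\mathrm{OPT}$. On the other machines it comes arbitrarily close to the guarantee of Lenstra, Shmoys and Tardos. No further assumption is made on the processing times. In particular, a job may be large on one machine and tiny on another.

Instances in which all machines are separated contain the Santa Claus problem, and under Almost-ETH no polynomial-time algorithm beats 2 on them by a constant. Even with only two distinct processing times, the best ratio published for quasi-polynomial time was $2-1/\mathrm{polylog}(n)$.

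## 1 Introduction

We are given $n$ jobs and $m$ machines, and job $j$ has processing time $p_{ij}\in\mathbb N\cup\{\infty\}$ on machine $i$. We seek an assignment of jobs to machines that minimizes the maximum load. Write $N=n+m$.

Lenstra, Shmoys and Tardos [15] showed how to load each machine by at most $\mathrm{OPT}$ plus one job, which is a 2-approximation. The ratio has since been improved only to $2-1/m$ [17]. The configuration LP has integrality gap 2 [20].

The problem is closely tied to the Santa Claus problem, in which resources are distributed so as to maximize the least value received by a player. Bamas, Garg and Rohwedder [2] showed that Santa Claus is almost equivalent to finding relaxed perfect matchings in non-uniform hypergraphs. They gave an $O(\log\log n)$-approximation when all hyperedges are large, and asked what is possible when hyperedges may be small. Small hyperedges create long chains of displacements with no slack.

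Makespan minimization inherits this difficulty. Bamas et al. [3] proved that a constant ratio below 2 for makespan gives a constant ratio for Santa Claus. They proved the converse for instances with two distinct values. Together with [8], this yields the ratio $2-1/\mathrm{polylog}(n)$ in quasi-polynomial time for such instances. Azar, Panigrahi and Vardi [1] recently showed that, under Almost-ETH, no constant ratio below 2 is possible in polynomial time, even with two values. This leaves the question of what quasi-polynomial time can achieve.

We show that it achieves a constant improvement on every machine without medium processing times.

**Theorem 1.** *For every $h\in(0,1]$ there are $\varepsilon>0$ and a randomized algorithm with running time $N^{O(\log N)}$ times a polynomial in the input length that does the following. Given an instance and $T\ge\mathrm{OPT}$, it finds with high probability a schedule in which*

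1. *every machine $i$ with no $p_{ij}\in(\varepsilon T,T/2]$ has load at most $(2-\varepsilon)T$;*
2. *every other machine $i$ has load at most $(1+h)T+\max\{p_{ij}:p_{ij}\le T\}$.*

**Corollary 2.** *There is an absolute constant $\varepsilon>0$ such that a $(2-\varepsilon/2)$-approximation can be computed in the same time for each of the following classes.*

- *Instances in which, on each machine, the processing times avoid $(\varepsilon\,\mathrm{OPT},\mathrm{OPT}/2]$ or avoid $(0.9\,\mathrm{OPT},\mathrm{OPT}]$.*
- *Instances whose finite processing times are powers of one integer $B\ge1/\varepsilon$.*
- *Instances with two distinct finite processing times.*

We do not settle the general problem. A machine that can process both a medium job and a job of size close to $\mathrm{OPT}$ is covered only by the second guarantee. We also make no attempt to optimize $\varepsilon$, which is very small.

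**Overview of techniques.** Start from a fractional assignment. The difficult machines are those that are nearly full of small jobs and hold a tiny fraction of a large job. We call them *gates*. A gate can take a job of size close to $T$ only if it evicts small jobs of total size about $\varepsilon T$. These displace other jobs along paths of unbounded length, and the paths may end at further gates.

We run an ascending auction in which jobs bid for machines. A gate is opened only if it has a *plan*, that is, a tree of evictions with far more options than it needs. The auction does not follow the plans. They serve to prove that few opened gates fail, and for this the plans in use must have constant congestion at each price scale.

The main difficulty is to maintain this bound. A new plan cannot avoid all of the roughly logarithmically many layers of the old plans without a loss that grows with $N$. We therefore let it take over those parts of old plans that matter little to any opened gate. We measure what is left of a subtree by the *square* of its remaining slack. This bounds both the damage done by takeovers and the amount of material that must be protected from them.

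A second difficulty is specific to scheduling: opening a gate removes the spare capacity on which other plans rely. Within one plan we avoid such conflicts by a random coloring. Between plans, either the fractional solution rarely sends evicted jobs to the machine, in which case we can afford to reserve it, or the dual inequality of the auction bounds its price.

**Other related work.** Ratios below 2 are known for restricted assignment: as an integrality gap [19], in quasi-polynomial time [14], and in polynomial time for two sizes [9]. Trees of displacements go back to [5, 8]. For max-min degree arborescence, where displacement paths have length one, Bamas and Rohwedder [4] obtained the ratio $\mathrm{poly}(\log\log n)$ and Li [16] a constant, both in quasi-polynomial time.

Like Li, we obtain a distribution over trees from a minimum-cost single-source algorithm by the method of Carr and Vempala [7]. Our single-source algorithm is a recursive greedy in the spirit of [10]. The auction follows Bertsekas [6]; see [12] for a combinatorial 2-approximation. Charging a displaced bid to one of twice its weight is familiar from streaming matching [11]. Letting one path take over the suffix of another is used in [8].

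## 2 Scheduling with separated machines

In this section we prove Theorem 1. Scale so that $T=1$ and forbid all pairs with $p_{ij}>1$. A job with some $p_{ij}\le\varepsilon/n$ is put on that machine at the very end, which adds at most $\varepsilon$ to each load. So we assume that all sizes exceed $\varepsilon/n$.

Logarithms are binary. We use the constants
$$G=2^{10},\qquad D=64G^2,\qquad \mu=h/4,\qquad \gamma=\frac1{80\Lambda},$$
where $\Lambda$ is an absolute power of two fixed in Appendix B. Let $K$ be a power of two such that $C_0=\log K+5$ satisfies $(C_0+1)/K\le1/(2\Lambda)$. Then choose $\tau,\eta,1/Q,\varepsilon$ in this order, each sufficiently small in terms of all previous constants. The letter $C$ denotes constants that do not depend on $Q$ or $\varepsilon$.

A machine is *separated* if it has no size in $(\varepsilon,1/2]$. On such a machine a job is *small* if its size is at most $\varepsilon$, and *large* otherwise. A large job is *huge* if its size exceeds $1-\gamma$.

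Section 2.1 extracts the structure we need from a fractional assignment. Section 2.2 describes the auction, and Section 2.3 explains which gates it may open. Section 2.4 shows that it terminates.

### 2.1 Gates and plans

Let $x$ be a fractional assignment of all jobs with loads at most 1, in which the mass $y_i$ of large jobs on each separated machine $i$ is at most 1. Every schedule of makespan at most 1 has these properties. The two lemmas of this subsection are proved in the appendix.

**Lemma 3.** *In polynomial time we can compute a fractional assignment $\bar x$, a set of separated machines called gates, and a set of jobs called vertices. Each vertex has a separated home machine, to which $\bar x$ assigns at least $\mu/4$ of it. Moreover, the following hold in $\bar x$.*

1. *Each machine that is not separated has load at most $1+\mu$.*
2. *Each gate $g$ has $y_g<\eta$, and its small jobs have load at most $1-y_g/2+\varepsilon$. Its mass of huge jobs is at most twice that in $x$, and so is its mass of other large jobs. The vertices at home on $g$, called its ports, are small on $g$ and have total size in $[0.8,2]$.*
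3. *On each other separated machine, the small jobs have load at most $1-\eta/3$ and the large jobs have mass at most 1. Either exactly one vertex is at home there and it is large, or none is and the large jobs have mass at most $1-\mu/4$.*

We divide the machines into *bins*, writing $s_{jb}$ for the size of job $j$ in bin $b$.

- A machine that is not separated is a single bin. Its capacity is $1+2\mu$ plus its largest size.
- A separated machine that is not a gate has a bin of capacity $1-2\varepsilon$ for small jobs. It also has a *slot*, a bin of capacity 1 in which every large job has size 1.
- A gate has a *door*, which holds at most one large job, and a bin for small jobs. The gate is *open* while the door holds a huge job. The capacity of the bin is then $1-2\varepsilon$, and it is $1+\gamma/2$ otherwise.

Any assignment of all jobs to bins and doors within these capacities proves Theorem 1.

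A *move* sends a vertex to an allowed machine other than its home. If it goes to a slot that is home to a vertex $v$, the move *leads to $v$*. If it goes to a gate on which it is huge, the move *leads to that gate*. Every other move is an *exit*. The bin or door that it enters is its *outlet*, and an exit into a door has size 1.

An *eviction tree* is a rooted tree in which each node $\nu$ has a gate $g$ and a weight $\omega(\nu)$, which is a power of two. The edges of $\nu$ correspond to distinct ports of $g$. The edge $e$ for port $j$ has as weight $\omega(e)$ the largest power of two not exceeding $\Lambda p_{gj}\,\omega(\nu)$. In particular, $\omega(e)\le\omega(\nu)/2$.

The edge $e$ is a path of moves starting at $j$. It ends with an exit or at a gate, and in the latter case $\nu$ has a child at this gate with weight $\omega(e)$. The *level* of an exit of size $s$ is the least power of two that is at least $\omega(e)/s$. The root has depth 0, and the depth $d(e)$ of an edge is one more than that of its node.

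A *plan* is an eviction tree with the following properties.

- **(P1)** The edges of each node $\nu$ have total weight in $[G\omega(\nu),2G\omega(\nu)]$.
- **(P2)** Edges of equal weight are vertex-disjoint, and no two nodes have the same gate and weight.
- **(P3)** Exits of the same level into the same outlet have total size at most 2. They have total size at most $2\gamma$ if the outlet is the bin of a gate at which the plan has a node.

Multiplying all weights by a power of two gives another plan.

**Lemma 4.** *In randomized time $N^{O(\log N)}$ times a polynomial in the input length, we can find with high probability one of the following. The first is a linear inequality that $x$ violates and every schedule of makespan at most 1 satisfies. The second is a list of plans $P$ with root weight 1 and depth $O(\log^2N)$, with numbers $\lambda_P>0$, such that for every gate $g$ and every move $(j,i)$*
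$$\sum_{P\text{ rooted at }g}\lambda_P=\sum_{j\text{ huge on }g}x_{gj},\qquad\quad \sum_P\lambda_P\sum_{e\in P:\ (j,i)\in e}D^{d(e)}\le x_{ij}.\tag{1}$$

We run the ellipsoid method [13] on the convex hull of the schedules of makespan at most 1. As separation oracle we use the constraints on $x$ stated above, followed by Lemma 4. Since the hull is nonempty, we obtain a point $x$ together with plans satisfying (1). Both are fixed from now on.

### 2.2 An ascending auction

The auction applies to any system of bins and gates with sizes at most 1. We use it once more in Appendix B.

Each bin has an integer price $u_b$ and each job has a price $z_j$, all initially 0. Each door has a *record* $v_g$, initially $1/2$. An *offer rule* may offer a door to a job at some weight $\omega>v_g$ that is a power of two.

While some job $j$ is unassigned, it selects its cheapest option. A bin $b$ costs $s_{jb}u_b$, and a door offered at weight $\omega$ costs $\omega/Q$. We replace $z_j$ by the maximum of $z_j$ and this cost.

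- If $j$ selects a bin $b$, it enters $b$ with the *tag* $u_b+1$.
- If $j$ selects a door $g$, we call this an *activation* of weight $\omega$. The job displaces the current occupant, if any, and $v_g$ becomes $\omega$. If $j$ is huge on $g$, the activation has *budget* $\Lambda\omega$.

Then, as long as a bin $b$ exceeds its capacity, we apply the first applicable rule.

1. If $b$ belongs to an open gate and $u_b$ is at least the current budget, the activation *fails*. The job leaves the door, so the gate is no longer open.
2. If a job in $b$ has tag $u_b$, evict one such job.
3. Increase $u_b$ by 1.

Let $A$ be the total weight of all activations so far. Let $A_{\rm fail}$ be the weight of those that failed, and $A_{\rm live}$ the weight of those whose job is still in the door. Let $L_b$ be the current load of $b$. Let $\beta_g$ be the largest budget used at $g$, or 0 if there is none.

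**Lemma 5.** *Let $\bar x$ assign a fraction $1-d_j$ of each job $j$ to bins, with loads $\bar L_b$. The following hold between steps, and also just after a price $z_j$ is updated.*

1. *We have $z_j\le s_{jb}u_b$ for every allowed pair, and*
$$\sum_{j,b}\bar x_{jb}(s_{jb}u_b-z_j)+\sum_b(L_b-\bar L_b)u_b+\frac{A_{\rm live}}Q+\sum_{j\text{ unassigned}}z_j\ \le\ \sum_jd_jz_j+n.\tag{2}$$
2. *If $u_b>0$, then $L_b$ is at least the capacity of $b$ minus its largest size. For a gate $g$ this refers to the open capacity, but it also holds with the larger capacity if $u_b>\beta_g$.*
3. *$A\le2(A_{\rm live}+A_{\rm fail})$.*

*Proof.* Bin prices never decrease, so $z_j\le s_{jb}u_b$. All tags in $b$ are at least $u_b$, so a job in $b$ has $z_j\ge s_{jb}(u_b-1)$. A job in a door has $z_j\ge\omega/Q$. Summing these lower bounds and writing $\sum_jz_j=\sum_{j,b}\bar x_{jb}z_j+\sum_jd_jz_j$ gives (2).

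A price rises, or a job leaves a bin, only when the bin is overfull. This gives the first claim in part 2. If $u_b>\beta_g$, then the price was last raised while $g$ was not open, and every later opening failed before any eviction. This gives the second claim.

Finally, an activation that is neither live nor failed was displaced by the next activation at its door, which has at least twice its weight. So these activations have total weight at most $A/2$. ∎

For a vertex $v$ with home bin $b$, write $\zeta_v=s_{vb}u_b\ge z_v$. If a move of $v$ leads to $v'$, then $z_v\le\zeta_{v'}$.

**Lemma 6.** *Consider paths of moves whose weights are powers of two, such that paths of equal weight are vertex-disjoint. Suppose that each path of weight $\omega$ starts at a vertex with $\zeta\ge\omega$ and ends at a vertex with $z<\omega/2$. Then their total weight is at most $2\sum_v(\zeta_v-z_v)$.*

*Proof.* The intervals $[z_v,\zeta_v]$ along such a path cover $(\omega/2,\omega]$. For each vertex, the paths through it have distinct weights, so their intervals $(\omega/2,\omega]$ are disjoint. ∎

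### 2.3 Reservation of plans

We now define the offer rule. It maintains a *reserved forest*, into which scaled copies of the plans from Lemma 4 are inserted. The roots of the forest are the nodes that have been activated.

**Arms and values.** On insertion, each edge of a plan becomes an *arm* of the same weight. An arm is an out-tree of vertices joined by moves, rooted at its port and possibly empty, together with a set of *leaves*. There are four kinds of leaves.

- An exit has value 1.
- A node $\nu$, which has the weight of the arm, has value $f(\nu)=\max\{0,2a(\nu)-1\}^2$. Here the *health* $a(\nu)$ is the average value of the arms of $\nu$, weighted by their weights.
- A *spent leaf* replaces a node that has been activated, and keeps the value this node had at that moment.
- A *coupon* is defined below.

Exits and nodes are attached to a vertex of the arm by the corresponding move. The value of an arm is the minimum of 1 and the smallest total value its leaves have had since it was completed. Thus values never increase. We maintain that arms of equal weight are vertex-disjoint, and that the leaves of each arm have total value less than 2.

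For each edge $e$ of each plan $P$ in (1) and each power of two $\omega$, there is one coupon $(e,\omega)$, of value $\lambda_PD^{d(e)}/\eta$. It can be issued only once, and only to an arm of weight $\omega$. By splitting the plans into $N^{O(\log N)}$ identical copies, we may assume that all coupon values are at most 1.

**Sensitivity.** A root has sensitivity $\sigma=1$. An arm $e$ of a node $\nu$ has $\sigma(e)=\sigma(\nu)/G$. An exit has the sensitivity of its arm. A node $\nu'$ that is a leaf of $e$ has
$$\sigma(\nu')=4\sqrt{f(\nu')}\,\sigma(e).$$

As a function of the health, $f$ is convex with derivative $4\sqrt f$. By (P1) and induction along the path to the root, we obtain:

> **(S)** If the leaves of an arm $e$ lose value $\Delta$, then $\omega(\rho)a(\rho)$ drops by at most $\sigma(e)\omega(e)\Delta$, where $\rho$ is the root above $e$.

In particular, deleting a node or exit of weight $\omega$ and sensitivity $\sigma$ causes a drop of at most $\sigma\omega$.

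Put $\tau_k=\tau(8G)^{-k}$. An object is *$k$-protected* if its sensitivity exceeds $\tau_k$. The parts of a new plan at depth $k$ will disturb only objects that are not $k$-protected.

**Pieces.** The bin of a gate is *quiet* if $\sum_P\lambda_P\sum_eD^{d(e)}s_e<\eta$, where $e$ ranges over the edges of $P$ that exit into this bin and $s_e$ is the size of the exit.

A *place* is a pair $(o,t)$ of an outlet and a power of two. An exit has one *piece*, of its own size, at its outlet and level. A node of weight $\omega$ has a piece of size 1 at the door of its gate and level $\omega$. If the bin of its gate is quiet, it also has a piece of size 1 at this bin for every level $t\in[\Lambda\omega/K,4\Lambda\omega]$.

A piece has the weight, depth and sensitivity of its exit or node. Activated nodes keep their pieces forever. We record three facts.

- By (P2) and (P3), one plan has pieces of total size at most $C_0$ at any place, and at most 3 at a place of a door.
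- A piece of size $s$ at level $t$ has weight at most $Kts$.
- The sum of $ts$ over the pieces of one node or exit is at most $9\Lambda$ times its weight.

Set $c_o=\gamma$ for doors and quiet bins, and $c_o=1/\eta$ for all other outlets. A place $(o,t)$ becomes *$k$-marked*, permanently, once its $k$-protected pieces have total size at least $c_o$.

**Offers.** Scale a plan $P$ to root weight $W$. A node or exit of depth $k$ is *blocked* if one of its pieces lies at a $k$-marked place. An edge $e$ of scaled weight $\omega$ is blocked if

- its end is blocked, or
- the coupon $(e,\omega)$ has been issued, or
- its last vertex has $\zeta>\omega/4$.

Give each blocked edge value 0 and each other edge the value of its end, and compute healths bottom-up. We call $W$ *admissible* for $P$ if the root is not blocked and has health above $1/2$. A weight that is inadmissible stays so.

A job that is large but not huge on $g$ is offered the weight $2v_g$. A huge job is offered the least weight above $v_g$ that is either admissible for a plan rooted at $g$, or the weight of a non-root node of the forest at $g$ with positive value.

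If the job accepts such a node, we detach the node with its subtree, make it a root, and leave a spent leaf behind. If it accepts a plan, we turn the blocked edges into empty arms, drop what lies below them, and insert the rest as a new tree in two steps.

*Step 1: pieces.* Every place $(o,t)$ has a counter for each depth $k\ge0$, to which we add the sizes of the new pieces of depth $k$. If the counter reaches $c_o2^{-k}$, we reset it to 0 and perform a *$k$-purge*. This deletes every older exit or node, with its subtree, that has a piece at this place and was not $k$-protected before the insertion.

*Step 2: arms.* We treat the weights in increasing order. The new arms of the current weight start empty. Suppose that one of them has leaves of total value below 1 and has not reached the end of its path. Then it advances to the next vertex $v$ of its path. If $v$ lies in an arm of the same weight, the advancing arm takes over $v$ and everything attached below $v$. On reaching its last vertex, it also receives its own exit or child as a leaf.

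The paths of the plan are disjoint by (P2). So a new arm can lose only old material, and if it does, it may advance again. When no arm can advance, we discard leaves one by one from each new arm until their total value is below 2. This completes the new arms of this weight. Nodes and exits of the plan that were not reached are discarded.

Each new arm has value 1 or at least the value of its own end. By induction, the new root has health above $1/2$.

**Protection.** After every activation of a node, we update the marks. Then each arm that is $k$-protected for the first time collects coupons as follows. Let $\omega$ be its weight. The arm visits its vertices, parents before children. At a vertex $v$, it is issued, one at a time, the unissued coupons $(e,\omega)$ of the depth-$k$ plan edges $e$ through $v$.

If the collected value reaches 1, the process stops. The collected coupons then replace all leaves of the arm, and the current vertex and all unvisited vertices are dropped. A coupon collected at $v$ is attached to the parent of $v$, or to the arm itself if $v$ is the port. If the collected value never reaches 1, the arm is left unchanged.

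In both cases no value changes, and every depth-$k$ plan edge that meets the arm has had its coupon of weight $\omega$ issued. A completed arm never gains vertices. Hence an unblocked edge of depth $k$ meets no $k$-protected arm of its weight.

**Lemma 7.** *At all times the following hold.*

1. *At every place $(o,t)$, the pieces have total size at most $3c_o$, apart from those of one inserted plan.*
2. *The total weight $M_k$ of all nodes and arms that have ever been $k$-protected is at most $2AD^k/\tau^2$.*
3. *The activated nodes of health below $1/4$ have total weight at most $A/25$.*

*Proof.* For part 1, consider the last purge at the place, if there is one, and say it is a $k$-purge. It was triggered by unblocked pieces of depth $k$, so the place was not $k$-marked. The older pieces that survive it therefore have total size below $c_o$. Insertions without a purge have since added at most $\sum_kc_o2^{-k}=2c_o$.

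For part 2, sensitivities increase only within the tree of a newly activated node $\rho$. By (P1), the arms of a node $\nu$ satisfy $\sum_e\omega(e)\sigma(e)^2\le\frac2G\,\omega(\nu)\sigma(\nu)^2$. The nodes that are leaves of an arm $e$ satisfy
$$\sum_{\nu'}\omega(\nu')\sigma(\nu')^2=16\,\omega(e)\sigma(e)^2\sum_{\nu'}f(\nu')\le32\,\omega(e)\sigma(e)^2 .$$
This is where the square in the definition of $f$ is needed. It follows that $\sum\omega\sigma^2\le2\omega(\rho)$, summed over the nodes and arms of the tree. So those that are $k$-protected have total weight at most $2\omega(\rho)/\tau_k^2=2\omega(\rho)D^k/\tau^2$.

For part 3, we bound the total drop of $\omega(\rho)a(\rho)$ over all roots $\rho$ since their activation. Only Steps 1 and 2 cause drops. A plan of root weight $W$ has edges of total weight at most $(2G)^kW$ at depth $k$.

In Step 2, charge each old leaf that was taken over to the new arm that holds it when the advancing ends. A new arm advances only while it holds value below 1, and it gains old leaves of value below 2 each time. So it is charged value below 3. Each leaf charged to it comes from an old arm that its path meets. If the new arm has depth $k$, that old arm was not $k$-protected. By (S), the drop is at most $\sum_{k\ge1}3\tau_k(2G)^kW=\tau W$.

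In Step 1, a $k$-purge at $(o,t)$ causes a drop of at most $\tau_kKt(C_0+3c_o)$, by part 1. We charge it to the pieces that filled the counter, whose sum of $ts$ is at least $tc_o2^{-k}$. A plan of root weight $W$ is thus charged at most
$$\sum_{k\ge0}\tau_k2^k\,\frac{4KC_0}\gamma\cdot9\Lambda(2G)^kW=\frac{72KC_0\Lambda}{\gamma}\,\tau W.$$

For small $\tau$, the total drop is at most $A/100$. Every node has health above $1/2$ when it is activated, so part 3 follows. ∎

### 2.4 Termination of the auction

Fix a moment of the auction. We apply Lemma 5 to the assignment $\bar x$ of Lemma 3, so $d_j$ is the mass of job $j$ on doors. Write $u_g$ for the price of the bin of gate $g$, and put
$$R=\sum_jd_jz_j+4\varepsilon\Lambda A+n .$$

Consider a bin with positive price. By Lemmas 3 and 5, the difference $L_b-\bar L_b$ is

- at least 0 for a slot that is home to a vertex;
- at least $y_g/2-4\varepsilon$ for the bin of a gate with $u_g\le\beta_g$;
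- at least $y_g/2+\eta/4$ for the bin of a gate with $u_g>\beta_g$;
- at least $\eta/4$ for every other bin.

Call the bins of the last two kinds *loose*. Since $\sum_g\beta_g\le\Lambda A$, inequality (2) gives
$$\sum_{j,b}\bar x_{jb}(s_{jb}u_b-z_j)+\sum_g\frac{y_gu_g}2+\frac\eta4\sum_{b\text{ loose}}u_b+\frac{A_{\rm live}}Q+\sum_{j\text{ unassigned}}z_j\ \le\ R.\tag{3}$$
All terms on the left are nonnegative. In particular, $\sum_v(\zeta_v-z_v)\le4R/\mu$.

Let $e$ be a plan edge that starts at port $j$ of gate $g$. Define $\pi(e)$ as $p_{gj}u_g$ plus the sum of $s_{vb}u_b-z_v$ over the moves of $e$ into bins. By induction along $e$, every vertex of $e$ has $\zeta\le\pi(e)$. If $e$ exits into a bin $b$ with size $s$, then also $su_b\le\pi(e)$.

By (1), the sum of $\lambda_PD^{\text{depth}}$ over all plan nodes at $g$ is at most $2y_g$. The ports of $g$ have total size at most 2, and $x\le2\bar x$ by the construction in Appendix A. Hence (1) and (3) give
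$$\Pi:=\sum_P\lambda_P\sum_{e\in P}D^{d(e)}\pi(e)\ \le\ 4D\sum_gy_gu_g+2R\ \le\ 10DR.\tag{4}$$
Therefore the gate bins that are not quiet have total price at most $\Pi/\eta\le CR$.

**Lemma 8.** $QR\le A/25+O(N)$.

*Proof.* Let $B=\sum_P\lambda_P\sum_WW$, where $W\ge1$ ranges over the weights that are inadmissible for $P$.

For each plan $P$ rooted at $g$, the least admissible weight above $v_g$ is at most $2v_g$ plus twice the sum of the inadmissible weights of $P$. That weight was available at all earlier times too. So it bounds $Qz_j$ for every job $j$ that is huge on $g$. Every other large job on $g$ has $Qz_j\le2v_g$. By Lemma 3, (1) and $\sum_gv_g\le A+m$,
$$Q\sum_jd_jz_j\le4\eta(A+m)+4B.$$

It remains to bound $B$. Let $B_k$ be the total weight of the blocked edges of depth $k$, or of the blocked roots if $k=0$. Here we sum over all scales and all plans, and count plan $P$ with the factor $\lambda_P$. A plan in which nothing is blocked has health 1, and $f$ is 4-Lipschitz. So an inadmissible weight $W$ is at most twice the sum of $(4/G)^k\omega$ over the blocked objects, where $k$ is the depth and $\omega$ the weight of the object. Thus
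$$B\le2\sum_k(4/G)^kB_k.$$

There are three reasons for blocking.

*Coupons.* An arm collects depth-$k$ coupons at most once, and their value is below 2. They contribute at most $2\eta D^{-k}M_k$ to $B_k$.

*Marks.* An arm has at most one exit, so the $k$-marked places satisfy $\sum tc_o\le9\Lambda M_k$. Consider the depth-$k$ pieces of all plans at an outlet $o$, counted with the factors $\lambda_P$. By (1), their total size is at most $2C_0\eta D^{-k}$ if $o$ is a door or a quiet bin, and at most $D^{-k}$ otherwise. In both cases it is at most $c_o\cdot2C_0\eta D^{-k}/\gamma$. Each piece lies at a given level for only one scale. So marks contribute at most $K\cdot9\Lambda M_k\cdot2C_0\eta D^{-k}/\gamma$.

*Prices.* An edge $e$ is blocked for this reason only at weights below $4\pi(e)$. This contributes at most $8\Pi$.

By Lemma 7, $D^{-k}M_k\le2A/\tau^2$. For small $\eta$ we therefore have $B\le A/1000+CR$, and so
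$$QR\le A/100+m+CR+4\varepsilon\Lambda QA+Qn .$$
The lemma follows for $Q\ge2C$ and $4\varepsilon\Lambda Q\le1/100$. ∎

**Lemma 9.** $A_{\rm fail}\le A/10+O(N)$.

*Proof.* By Lemma 7, the failed nodes of health below $1/4$ have total weight at most $A/25$. Let $A'$ be the weight of the other failed nodes. By (P1), the sum of weight times value over their arms is at least $GA'/4$. We bound this sum from above.

The gate of a failed node $\nu$ has $u_g\ge\Lambda\omega(\nu)$. So the port of each of its arms has $\zeta\ge\omega$, where $\omega$ is the weight of the arm. By Lemma 6, the arms that contain a vertex with $z<\omega/2$ have total weight at most $8R/\mu$.

In each remaining arm, all vertices have $z\ge\omega/2$. The value of an arm is at most the total value of its leaves. So it suffices to sum weight times value over the leaves of these arms.

*Spent leaves* contribute at most $A$.

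*Coupons.* A coupon $(e,\omega)$ was collected at a vertex of $e$. This vertex is the port, or a move leads to it from a vertex of the arm. Either way it has $\zeta\ge\omega/2$, so $\omega\le2\pi(e)$. Coupons thus contribute at most $4\Pi/\eta$.

*Nodes and exits at doors.* Suppose that a node at $g$ has positive value and weight $\omega>v_g$. Then it has been available ever since its insertion. The vertex it is attached to had $z\le\zeta\le\omega/4$ at that time, and has paid at most $\omega/Q$ in every step since. This contradicts $z\ge\omega/2$. Similarly, an exit into the door has $\omega/2\le2v_g/Q$.

So all these leaves have level at most $v_g$. By Lemma 7, each place of a door holds size at most 4. The contribution is at most $8\sum_gv_g\le8(A+m)$.

*Exits into bins.* An exit of size $s$ into $b$ has $su_b\ge\omega/2$, so its level $t$ is at most $4u_b$. Its weight is at most $ts$. By Lemma 7, bin $b$ contributes at most $8u_b(C_0+3/\eta)$. By (3) and (4), the loose bins and the gate bins that are not quiet contribute at most $CR$ together.

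There remain the quiet bins with $0<u_g\le\beta_g$. The activated node with budget $\beta_g$ has a piece of size $1>3\gamma$ at every level in $[\beta_g/K,4\beta_g]$. At these places its plan must be the exceptional one in Lemma 7. By (P3), the exits at each of them have total size at most $2\gamma+3\gamma$. The bin therefore contributes at most
$$8\beta_g\cdot5\gamma+\frac{\beta_g}K(C_0+1)\le\frac{\beta_g}\Lambda ,$$
and these terms sum to at most $A$.

Altogether, $GA'/4\le10A+8m+CR$. For $Q\ge C$, Lemma 8 bounds this by $11A+O(N)$. As $44/G+1/25<1/10$, the lemma follows. ∎

*Proof of Theorem 1.* By Lemma 5, inequality (3), and Lemmas 8 and 9,
$$A\le2(QR+A_{\rm fail})\le0.28A+O(N).$$
Hence $A=O(N)$ and $R=O(N)$ throughout the auction. By (3), every job pays $O(N)$ for the option it selects. Since sizes exceed $\varepsilon/n$, all tags and bin prices are $O(N^2)$.

A job that enters a bin at price $u$ can be evicted only after this price has risen. So each job enters each bin $O(N^2)$ times. Moreover, every activation has weight at least 1. The auction thus stops after polynomially many steps, each taking time $N^{O(\log N)}$. When it stops, all jobs are assigned within the capacities. ∎

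*Proof of Corollary 2.* Take $h=1/20$. Try all values $T$ of the forms $\lfloor(1+\varepsilon/4)^k\rfloor$, $p_{ij}-1$ and $2p_{ij}-1$ in the relevant range. Abort runs that exceed the time bound, and keep the best schedule.

The least candidate $T\ge\mathrm{OPT}$ is at most $(1+\varepsilon/4)\mathrm{OPT}$. No processing time lies in $(\mathrm{OPT},T]$ or in $(\mathrm{OPT}/2,T/2]$. For the first class, Theorem 1 gives makespan at most $(2-\varepsilon)T\le(2-\varepsilon/2)\mathrm{OPT}$. The second class is contained in the first.

An instance with two values $p<q$ belongs to the first class unless $\varepsilon\,\mathrm{OPT}<p\le\mathrm{OPT}/2$ and $0.9\,\mathrm{OPT}<q\le\mathrm{OPT}$. In that case a flow computation gives each machine at most $\lfloor T/p\rfloor$ jobs, at most one of which has size $q$. The makespan is at most $q+T-p\le(2-\varepsilon/2)\mathrm{OPT}$. ∎

## 3 On the connection to the Santa Claus problem

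Instances in which every machine is separated already express the Santa Claus problem. The following is a coarse version of the reduction in [3].

Suppose that $n$ resources can be allocated so that every player receives value $V$. Call a resource *heavy* for a player who values it at $\varepsilon V/4$ or more. Ignore values below $V/(4n)$, and round the other non-heavy values down to powers of two. This leaves $L=O(\log n)$ value classes.

A bundle of value $V$ without heavy resources keeps value at least $3V/8$. Measure its value in each class in whole units of $V/(8L)$. At least $2L$ units remain. A *profile* distributes exactly $2L$ units among the classes, and there are polynomially many profiles.

**Machines.** Create a machine for each resource and a machine for each pair of a player and a profile.

**Jobs.** Each player has one job. It has size 1 on the player's profile machines and on the machines of the player's heavy resources.

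For each profile machine and each class, create as many jobs as are needed for resources of that class to reach the prescribed units. Each of these jobs has size 1 on the machines of the resources in its class. On the profile machine, their sizes are proportional to their class values and sum to 1. The values sum to at least $V/4$, so each such size is at most $\varepsilon$.

All machines are separated, and makespan 1 is feasible. In a schedule of makespan at most $2-\varepsilon$, each resource machine holds at most one job. Each player therefore receives a heavy resource, or receives value at least $\varepsilon V/4$ through the jobs evicted from a profile machine.

So Theorem 1 also yields a constant ratio in quasi-polynomial time for Santa Claus. By the reduction in [2], the same holds for relaxed perfect matchings with hyperedges of arbitrary size.

## 4 Conclusion

We showed that quasi-polynomial time suffices to beat the factor 2 by a constant on all machines without medium processing times. By [1], polynomial time does not suffice under Almost-ETH.

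The main open question is whether medium processing times can be allowed. We use their absence in two places. First, opening a gate leaves at most $O(\varepsilon)$ of its capacity unused, which gives the term $4\varepsilon\Lambda A$ in $R$. Evicting a medium job would waste a constant instead. Second, a machine with medium jobs serves as an outlet only because we let it hold $h$ more than the bound of [15]. A proof for all instances would have to avoid one of these two losses.

## A Proof of Lemma 3

We first distribute $x$ among *cells* of mass at most 1. On each separated machine take the small jobs, and on each other machine take all jobs. As in [18], sort them by decreasing size and cut their mass into consecutive cells of mass 1, the last one possibly lighter. If $s_t$ is the largest size in cell $t$, then $\sum_ts_t$ exceeds the load of these jobs by at most $s_1$.

The large jobs of a separated machine $i$ form one more cell if $y_i\ge\eta$. Otherwise they form two cells, one for the huge jobs and one for the rest.

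Cancel cycles in the bipartite graph of jobs and cells, preserving all totals, until the support is a forest. Root each tree at a job. We now define an assignment $\tilde x$ from the roots downwards.

- A job distributes what it does not send to its parent among its child cells, in proportion to the old masses.
- If a cell has a child job of old mass above $1/2$, this job fills the cell up to mass exactly 1. The other child jobs send nothing to the cell.

We claim that each job scales its masses on its child cells by at most 2. This is clear for a root and for a job that had mass at most $1/2$ on its parent. Now let $j$ fill a cell on which it had old mass $q$. The parent job of the cell had old mass at most $1-q$ there, so by induction its new mass is at most $2(1-q)$. This new mass is exactly what $j$ distributes in place of its old $1-q$, which proves the claim. In particular, a cell of mass below $\eta$ at most doubles.

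The *keeper* of a cell is its filling child, if that child has new mass at least $1/4$ in the cell. Otherwise it is the parent job, if that job has new mass above $3/4$. No job keeps two cells, since its mass would exceed 1. A cell without a keeper has new mass at most $3/4$.

Let $\bar x=(1-\mu)x+\mu\tilde x$, so that $x\le2\bar x$. A separated machine is a gate if $y_i<\eta$ and the keepers of its cells of small jobs have total size at least $0.8$. These keepers are its ports. The other vertices are the keepers of cells of large jobs.

A machine that is not separated has load at most 2 in $\tilde x$, which gives part 1. On a separated machine, the small jobs have load at most $1-y_i/2$ in $x$, and at most $\varepsilon$ more in $\tilde x$. This gives part 2, and the load bound in part 3 when $y_i\ge\eta$.

Now suppose that the keepers of the cells of small jobs have total size below $0.8$. The keeper of cell $t$ has size at least $s_{t+1}$, so the sum of $s_t$ over the kept cells is below $0.8+\varepsilon$. The load of the small jobs in $\tilde x$ is then at most
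$$\tfrac34(1+\varepsilon)+\tfrac14(0.8+\varepsilon)\le0.96 .$$
Their load in $\bar x$ is thus at most $1-\mu/25\le1-\eta/3$. The remaining claims of part 3 follow from the definition of keepers. ∎

## B Proof of Lemma 4

Set
$$G_2=2DG,\qquad \theta=\frac1{2^9G_2},\qquad G_1=\frac{2^{10}}\theta,\qquad G_0=2^7G_1,\qquad \Lambda=32G_0 .$$

Let $c_{ij}\ge0$ be costs. The cost $c(e)$ of an edge is the sum of the costs of its moves, and the cost $c(S)$ of a schedule is the sum of the costs of its pairs. For a plan, put $\hat c(P)=\sum_eD^{d(e)}c(e)$.

**Claim 10.** *In randomized time $N^{O(\log N)}$ times a polynomial in the input length, we can compute plans $P_g$ for some of the gates $g$, such that with high probability the following holds. For every schedule $S$ of makespan at most 1, each gate that receives a huge job in $S$ has a plan, and the sum of $\hat c(P_g)$ over these gates is at most $c(S)$.*

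*Proof of Lemma 4 from Claim 10.* Write $y'_g$ for the mass of huge jobs on $g$ in $x$. By Farkas' lemma, (1) is solvable unless there are $\alpha,c\ge0$ with
$$\sum_g\alpha_gy'_g\ge c\cdot x+1\qquad\text{and}\qquad\alpha_g\le\hat c(P)\ \text{ for every plan $P$ rooted at $g$}.$$
Here we consider only plans of depth $O(\log^2N)$, so the coefficients have polynomial length.

Run the ellipsoid method on this system, separating with the plans of Claim 10. If it reports that the system is empty, then the polynomially many plans it generated support a solution of (1).

Otherwise it reaches a pair $(\alpha,c)$ that satisfies the first inequality and has $\alpha_g\le\hat c(P_g)$ for all computed plans. By Claim 10, every schedule of makespan at most 1 satisfies the linear inequality $\sum_g\alpha_gy'_g\le c\cdot x$, with its own assignment vector in place of $x$. The given point $x$ violates it. ∎

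We prove Claim 10 in three steps.

### B.1 A tree inside a schedule

Color each gate red or blue, independently and uniformly. Give an outlet the *allowance* $\kappa_o=\gamma$ if it is the bin of a blue gate, and $\kappa_o=1$ otherwise. We will use nodes at blue gates only.

Fix a schedule $S$ of makespan at most 1, and call a gate *busy* if it receives a huge job. At a busy gate, $S$ moves away ports of total size at least $0.8-\gamma$. Follow the moves of $S$ from each such port. No move leads to a port, and at most one move of $S$ leads to any other vertex or to any gate. So we obtain disjoint paths, which end with exits or at distinct busy gates.

Start at a busy gate $g$ with weight 1, and omit the path that returns to $g$, if there is one. This gives an eviction tree $T_g$. Each path of $S$ occurs at a given depth in at most one of these trees. Hence the numbers $c_g=\sum_{e\in T_g}2^{-d(e)}c(e)$ satisfy
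$$\sum_{g\text{ busy}}c_g\le c(S).$$

At each node, delete the edge to a child with the most descendants. Then all nodes have depth at most $\log m$, and each keeps ports of total size at least $3/4$.

We claim that, with probability at least $1/5$, there is a subtree with the same root in which

- all nodes are blue;
- every node $\nu$ keeps ports of total size at least $1/16$, and hence edges of total weight at least $G_0\omega(\nu)$;
- the exits into each outlet $o$ have total size at most $\kappa_o$.

The exits into any outlet have total size at most 1, and those into the bin of a busy gate have total size at most $\gamma$. So we only have to avoid exits into the bins of blue gates that are not busy.

First expose the colors of the gates that are not busy. Working bottom-up, assign to each node either this coloring or its complement, whichever suits at least half of its ports by size. An edge to a child is suited by the coloring assigned to that child. By symmetry, with probability at least $1/2$ there is a subtree without bad exits in which every node keeps size at least $3/8$.

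Now expose the colors of the busy gates. Call a node of this subtree *good* if it is blue and its ports that lead to exits or good children have total size at least $1/16$. Different children are good independently. Suppose that each is good with probability at least $2/5$. Then this total size has mean at least $0.15$ and variance at most $2\varepsilon$. By Chebyshev's inequality, the node is also good with probability at least $2/5$. The claim follows by induction.

It now suffices to compute a plan with $\hat c(P_g)\le c_g$ whenever such a subtree exists. Indeed, we repeat with polynomially many colorings and keep the cheapest plan. With high probability it then meets the bound for the schedule that minimizes $c_g$, and hence for all schedules.

### B.2 Disjointness at each depth

We first compute an eviction tree $T'$ with root weight 1, blue nodes of depth at most $\log m$, and total cost at most $c_g$. It will have the following properties.

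- Each node $\nu$ has edges of total weight at least $G_1\omega(\nu)$.
- Edges of equal weight and depth are vertex-disjoint and do not lead to the same gate.
- Exits of equal outlet, level and depth have total size at most $2\kappa_o$.

For each weight and depth we keep a flow network of moves, with unit capacities on arcs, vertices and gates. We split vertices and gates in the usual way. Each blue gate is a sink, and each exit has a sink of its own. A residual arc costs $c_{ij}$ if it is a move that has never carried flow in this network, and 0 otherwise. For each outlet, level and depth we record the total size of the exits used so far.

The procedure $\mathrm{Build}(g,\omega,d)$ fails if $d>\log m$. Otherwise it repeats the following step until it has chosen edges of total weight at least $G_1\omega$.

Try every unused port of $g$, in the network of its weight and of depth $d+1$. Try every sink reachable from it, except exits whose recorded size is already at least $\kappa_o$. Augment along a cheapest residual path. If the sink is a gate, call Build for it, with the weight of the port and depth $d+1$. Among the successful trials, keep one of least total cost per unit of port weight and undo the others. If no trial succeeds, fail.

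The running time is $N^{O(\log N)}$. A successful call chooses edges of total weight at most $2G_1\omega$. Decomposing the final flows into paths gives $T'$.

For the analysis, a *witness* for a call is a tree rooted at its gate and weight that respects the depth limit. Each node $\nu$ is blue and has edges of total weight at least $G_0\omega(\nu)$. Each edge is either *lost* or a path in the current residual network, and these paths are arc-disjoint. Exits of equal outlet, level and depth have total size at most $\kappa_o$.

Let $\phi(e)=1$ for a lost edge. For an edge that ends with an exit, let $\phi(e)$ be the recorded size divided by $\kappa_o$. For all other edges let $\phi(e)=0$. Writing $r(e)$ for the depth relative to the call, define
$$\Phi=\frac1\omega\sum_e\Big(\frac8{G_0}\Big)^{r(e)}\omega(e)\phi(e),\qquad\quad \Psi=\sum_e2^{-r(e)}\,\mathrm{cost}(e).$$

We show by induction that a call which has a witness with $\Phi\le1/2$ succeeds at cost at most $\Psi$. The subtree of Section B.1 is a witness for the first call, with $\Phi=0$ and $\Psi\le c_g$.

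We update the witness after each augmentation that is kept, including those made in recursive calls. Subtract the augmenting path from the witness flow in its network, and decompose the difference in the new residual network. All but at most one of the witness ports are again joined to distinct witness sinks. We declare the remaining edge lost. The subtrees stay with their sinks, which is consistent because they all have the same weight and depth. The new paths use only old witness arcs and arcs of cost 0, so $\Psi$ does not increase.

An augmentation of weight $\omega'$ loses weight at most $\omega'$ in this way. If it ends with an exit of size $s$ and level $t$, it also raises $\phi$ by $s/\kappa_o$ on edges of total weight at most $t\kappa_o$. This adds at most $ts\le2\omega'$ to $\sum_e\omega(e)\phi(e)$. The augmentations at relative depth $r$ have total weight at most $(2G_1)^r\omega$. So throughout the call
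$$\Phi\le\frac12+3\sum_{r\ge1}\Big(\frac{16G_1}{G_0}\Big)^r\le1 .$$

For an edge $e$ of the root, let $\Phi_e$ and $\Psi_e$ be the quantities of the witness below it, or 0 if there is none. Then
$$\sum_e\omega(e)\big(\phi(e)+\Phi_e\big)\le\frac{G_0\omega}8,\qquad\quad\sum_e\big(\mathrm{cost}(e)+\Psi_e\big)\le2\Psi .$$
So the edges with $\phi(e)+\Phi_e\le1/2$ and an unused port have total weight at least $G_0\omega/2$. By induction, each of them gives a successful trial of cost at most $\mathrm{cost}(e)+\Psi_e$. One of these trials costs at most $4\Psi/(G_0\omega)$ per unit of weight. The call therefore succeeds, at total cost at most $8G_1\Psi/G_0\le\Psi$.

### B.3 Disjointness across depths

To obtain (P2) and (P3), we run the auction of Section 2.2 on an auxiliary instance built from $T'$.

- Each pair $(g,\omega)$ that occurs as a node of $T'$ is a gate. Its bin is home to one job $(j,\omega')$ of size $p_{gj}$ for each port $j$ of $g$, where $\omega'$ is the weight of the port. The capacity equals the total size of these jobs, and it drops by $2G_2/\Lambda$ when the gate is open.
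- For each vertex $v$ that is not a port and each edge weight $\omega$ of $T'$, there is a job $(v,\omega)$ at home in a slot of its own.
- Each pair $(o,t)$ of an outlet and a level is a bin of capacity $2\kappa_o$.
- Job $(v,\omega)$ may stay at home or make any move that $T'$ makes from $v$ with weight $\omega$. Such a move goes to the corresponding slot of weight $\omega$, to a bin $(o,t)$, or to the door of a gate $(g,\omega)$, where the job is huge.
- One more job may only enter the door of the root, where it is huge.

Give a node or edge of $T'$ with weight $\omega$ and depth $d$ the auction weight $w=W\theta^d\omega$. Here $W=N^{O(\log N)}$ is a power of two. It is chosen to be at least twice the number of auxiliary jobs, and to make all auction weights and budgets integers.

A door offers the least auction weight of one of its nodes that exceeds its record. We run the auction with $4$ in place of $Q$ and $\Lambda\theta$ in place of $\Lambda$, and stop if the root fails.

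Apply Lemma 5 to the assignment that leaves every job at home. Only the extra job has $d_j>0$, and its price is at most $W/4$. A gate bin overflows only while it is open, so its price is at most its largest budget. If its price is positive, it is short of its home load by at most $2G_2/\Lambda+\varepsilon\le4G_2/\Lambda$. Hence
$$\sum_v(\zeta_v-z_v)+\sum_{(o,t)}\kappa_ou_{(o,t)}+\frac{A_{\rm live}}4+\sum_{j\text{ unassigned}}z_j\ \le\ R':=W+\frac A{128}.$$

The edges of a failed node $\nu$ have total auction weight at least $G_1\theta\,w(\nu)=2^{10}w(\nu)$. Each of them starts at a vertex with $\zeta\ge w(e)$. Edges of equal auction weight are disjoint in the auxiliary instance. By Lemma 6, those that contain a vertex with $z<w(e)/2$ have total auction weight at most $2R'$. We divide the others into two groups.

- An edge of depth $d$ that exits into $(o,t)$ has $W\theta^dt\le4u_{(o,t)}$. Each depth contributes size at most $2\kappa_o$ to this bin. So these edges have total auction weight at most $16\sum\kappa_ou_{(o,t)}\le16R'$.
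- An edge that leads to a child has a last vertex which once paid more than $w(e)/4$. So the record of the child's door is at least $w(e)$. These edges have total auction weight at most $2A$.

Thus $2^{10}A_{\rm fail}\le18R'+2A$. Together with $A\le2(4R'+A_{\rm fail})$, this gives $A\le9W$ and $A_{\rm fail}<W$. The root has auction weight $W$, so it never fails. As in the proof of Theorem 1, the auction terminates, now after $N^{O(\log N)}$ steps.

In the final assignment the root is open. Every open gate $(g,\omega)$ has lost ports of total size at least $2G_2/\Lambda$, and hence of total weight at least $G_2\omega$. Following the displaced jobs from the root gives an eviction tree that satisfies (P2) and (P3). For each weight it uses a move at most once, and only if $T'$ does, so its cost is at most $c_g$. The weights at least halve along each edge and take $O(\log^2N)$ values, which bounds the depth.

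Finally, form at each node $\nu$ of this tree $D$ disjoint groups of edges, each of total weight in $[G\omega(\nu),2G\omega(\nu)]$. Keeping one group per node gives a plan. If the groups are chosen uniformly at random, an edge of depth $d$ survives with probability at most $D^{-d}$. So the expected value of $\hat c$ is at most $c_g$, and a dynamic program over the tree finds a choice that is at least as good. This proves Claim 10. ∎
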